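\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[paper=a4paper,margin=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{question}{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\avg}{\operatorname*{avg}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Functional inequalities that cannot be transported from curved spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
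We prove that the Bakry--\'Emery criterion has no dimension-free converse, even up to Lipschitz maps and weak limits. We construct smooth probability measures on $\R^n$ whose density with respect to the standard Gaussian measure tends uniformly to $1$, and onto which every transport map from every weighted manifold with Ricci curvature at least $-\kappa$ and spectral gap at least $1$ has a diverging Lipschitz constant. The dimension and the topology of the source are arbitrary, and no upper curvature bound is assumed. These measures satisfy the Gaussian isoperimetric inequality with almost the optimal constant, but this cannot be certified by a change of Riemannian metric, by a lift to a curved space, or by transport from a log-concave measure. The proof combines a concentration estimate for the differential of a Lipschitz map with a semicontinuity argument for pulled-back differential forms.
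\end{abstract}

\section{Introduction}

We study whether a measure $\nu$ on $\R^n$ that satisfies strong functional inequalities must be a Lipschitz image of a space with a lower bound on its Ricci curvature. If so, the inequalities would be explained by curvature, since they follow on the source from the theory of Bakry and \'Emery \cite{BE,BL,BGL} and pass to its Lipschitz images. Theorem \ref{thm:main} shows that the answer is negative in the dimension-free setting, already for measures that are uniformly close to the Gaussian.

The model for this way of proving inequalities is Caffarelli's theorem \cite{Caf}: a measure more log-concave than the standard Gaussian measure $\gamma_n$ is a $1$-Lipschitz image of $\gamma_n$. The heat flow construction of Kim and Milman \cite{KM} extended the method beyond convexity. Neeman \cite{Nee} treated perturbations that are both bounded and semi-log-concave. Fathi, Mikulincer and Shenfeld \cite{FMS} treated log-Lipschitz perturbations, in Euclidean space and on manifolds; see also \cite{BP}. Their conjecture on the Brenier map was recently proved by Gw\'o\'zd\'z \cite{Gw}. Thus the perturbation theory of functional inequalities has a transport counterpart at first order. At order zero, where the inequalities are provided by the Holley--Stroock lemma \cite{HS}, a counterpart exists in dimension one \cite{Bob}. In higher dimensions the Brenier map cannot provide one (see \cite{CFJ} and \cite[Section 4]{Nee}), and Neeman asked whether another map can.

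There is no reason to insist on a Gaussian source. E.~Milman \cite{Mil} asked whether positively curved spaces are themselves contractions of the Gaussian, and Aryan \cite{Ar} and Dudarov and Mikulincer \cite{DM} showed that they need not be. Curved sources are used in practice whenever one replaces the Euclidean metric by a metric adapted to the measure, as in the work of Kolesnikov \cite{Kol} and of Kolesnikov and E.~Milman \cite{KoMi}. The natural class of sources therefore consists of all spaces with a lower curvature bound, in all dimensions. To our knowledge, no obstruction to transport from this class onto bounded perturbations of the Gaussian was known. None can come from a Poincar\'e, logarithmic Sobolev or isoperimetric inequality, or from eigenvalue estimates, because all of these are stable under bounded perturbations.

\subsection*{Main results}

\paragraph{Riemannian sources:} A \emph{weighted manifold} $(M,g,m)$ is a smooth, complete, connected Riemannian manifold without boundary, with a probability measure $m=e^{-V}d\mathrm{Vol}$, where $V$ is smooth. We write $\Ric_V=\Ric+\nabla^2V$.

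\begin{definition}
Let $\kappa\ge0$. A weighted manifold is \emph{$\kappa$-admissible} if
\[
\Ric_V\succeq-\kappa g\qquad\text{and}\qquad \Var_m(h)\le\int|\nabla h|^2dm\quad\text{for all } h .
\]
We denote by $\mathcal I_n(\kappa,L)$ the weak closure of the set of measures $T_\#m$, where $(M,g,m)$ ranges over all $\kappa$-admissible manifolds of all dimensions, and $T:M\to\R^n$ over all $L$-Lipschitz maps.
\end{definition}

Every $\mathrm{CD}(1,\infty)$ manifold, that is, every weighted manifold with $\Ric_V\succeq g$, is $0$-admissible. Products of $\kappa$-admissible manifolds are $\kappa$-admissible. For a measure $\mu$ on $\R^n$ we put $\Var(\mu)=\frac12\iint|x-y|^2d\mu d\mu$.

\begin{theorem}\label{thm:main}
For every $\kappa\ge0$ there is $C_\kappa<\infty$ with the following property. Let $0<\eps\le\frac12$, $L\ge1$ and
\[
\log n\ge(C_\kappa L/\eps)^{50}.
\]
Let $\mu$ be a probability measure on $\R^n$ with $\Var(\mu)\ge n$, whose Fourier transform tends to zero at infinity. Then there is a smooth function $f$ with $|f-1|\le\eps$ and $\int fd\mu=1$ such that
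\[
f\mu\notin\mathcal I_n(\kappa,L).
\]
\end{theorem}

The theorem applies to $\gamma_n$, to every isotropic absolutely continuous measure, and to the uniform measure on the sphere of radius $\sqrt n$. For $\mu=\gamma_n$ and $\eps=(\log n)^{-1/100}$ it gives measures whose Gaussian isoperimetric constant tends to the optimal value $1$, while every transport map from a $\kappa$-admissible manifold has Lipschitz constant at least $c_\kappa(\log n)^{1/100}$. We do not expect this rate to be sharp.

\paragraph{Changes of metric and Euclidean sources:} The following consequences are proved in Section \ref{sec:app}.

\begin{corollary}\label{cor:euc}
Let $\nu=f\gamma_n$ be given by Theorem \ref{thm:main} with $\mu=\gamma_n$.
\begin{enumerate}
\item The measure $\nu$ satisfies the Gaussian isoperimetric inequality with constant $\frac{1-\eps}{1+\eps}$. All eigenvalues of its diffusion operator are within a factor $\frac{1+\eps}{1-\eps}$ of the Gaussian ones.
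\item There is no smooth Riemannian metric $g\succeq L^{-2}\mathrm I$ for which $(\R^n,g,\nu)$ satisfies $\mathrm{CD}(1,\infty)$.
\item The measure $\nu$ is not an $L$-Lipschitz image of any log-concave measure, in any dimension, with Poincar\'e constant at most $1$.
\end{enumerate}
\end{corollary}

By the recent solution of the Kannan--Lov\'asz--Simonovits conjecture \cite{BKL,BK}, the third item covers all isotropic log-concave sources, up to a universal factor in $L$. The special case of the source $\gamma_n$ answers Neeman's question. In Section \ref{sec:app} we also obtain a single example in infinite dimension for which no Lipschitz constant works.

\paragraph{The method:} The density $f$ oscillates on a tree of nested thin slabs. To each node we attach two directions $\xi,\eta$ and a weighted area of the level sets of $\ip\xi T$. This area is bounded when $T$ is Lipschitz, and it does not decrease along the tree. An oscillation of $f$ in the direction $\eta$ forces it to increase, unless the differential of $T$ nearly degenerates on the span of $\xi$ and $\eta$. In that case a small rotation of $\xi$ or $\eta$ increases the area at first order and costs only a second-order term. This last step needs $T$ to be nondegenerate in most other directions, and it is here that we use $n\gg1$.

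Forcing a bounded geometric quantity to grow by means of nested oscillations is the idea of Burago and Kleiner \cite{BuK} and McMullen \cite{McM}. It was extended to non-injective maps by Dymond, Kalu\v za and Kopeck\'a \cite{DKK}. Those works concern maps between Euclidean domains of the same dimension, where the Jacobian equation prevents degeneracy. From a source of larger dimension even a smooth surjection of class $C^1$ can be degenerate everywhere, as Kaufman showed \cite{Kau}. The rotation step is in the spirit of Preiss's method of maximizing directional derivatives \cite{Pre}. Using Bochner's formula to produce almost parallel vector fields goes back to Cheeger and Colding \cite{CC}.

\section{Preliminaries}

Fix a $\kappa$-admissible manifold $(M,g,m)$. We write $\dv$ for the divergence with respect to $m$, $\cL=\dv\nabla$ and $P_s=e^{s\cL}$. Pointwise norms $|\cdot|$ of vectors and tensors are Hilbert--Schmidt norms, and $\|\cdot\|$ is the norm of $L^2(m)$. The inner product of bivectors is $\ip{a\wedge b}{c\wedge d}=\ip ac\ip bd-\ip ad\ip bc$. The letter $C$ denotes constants that depend only on $\kappa$.

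We use two standard consequences of the curvature bound \cite[Chapter 3]{BGL}, the gradient estimate and the integrated Bochner inequality:
\begin{align}
\Lip(P_sh)&\le e^{\kappa s}\Lip(h),\label{eq:grad}\\
\|\nabla^2h\|^2&\le\|\cL h\|^2+\kappa\|\nabla h\|^2\qquad\text{for $h$ in the domain of }\cL.\label{eq:boch}
\end{align}
The first one also holds for $\R^n$-valued maps, by applying it to each linear functional of the map. By completeness, $\int\dv X\,dm=0$ for every locally Lipschitz vector field with $|X|,\dv X\in L^1(m)$, which justifies the integrations by parts below. By the Poincar\'e inequality, Lipschitz functions belong to $L^2(m)$.

\begin{lemma}[Good scales]\label{lem:good}
Let $T:M\to\R^n$ be $L$-Lipschitz and $0<s_-<s_+\le1$. There is $s\in[s_-,s_+]$ such that
\[
\|T-P_sT\|^2\le\frac{2nL^2}{\log(s_+/s_-)}\,s,\qquad \|\cL P_sT\|+\|\nabla^2P_sT\|\le CL\sqrt{n/s}.
\]
\end{lemma}

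\begin{proof}
For $x\ge0$ we have $\int_0^\infty(1-e^{-sx})^2s^{-2}ds=2x\log2$. By the spectral theorem, $\int_0^\infty\|T-P_sT\|^2s^{-2}ds\le2\|\nabla T\|^2\le2nL^2$, which gives the first bound for some $s\in[s_-,s_+]$. The second holds for all $s\le1$, by $x^2e^{-2sx}\le x/s$ and \eqref{eq:boch}.
\end{proof}

A lower Ricci bound gives no control on the heat flow of $2$-forms. The next lemma is our substitute.

\begin{lemma}[Integration by parts]\label{lem:ibp}
Let $L\ge1$, let $u,v,h'$ be smooth and $L$-Lipschitz, let $h$ be Lipschitz, and let $\theta$ be bounded and locally Lipschitz. Put
\[
D=\|\nabla\theta\|+\sup|\theta|\,\big(\|\cL u\|+\|\cL v\|+\|\nabla^2u\|+\|\nabla^2v\|\big),
\]
and assume that $D<\infty$. Then
\[
\Big|\int\theta\ip{\nabla h}{\nabla v}dm\Big|+\Big|\int\theta\ip{\nabla h\wedge\nabla h'}{\nabla v\wedge\nabla u}dm\Big|\le3L^3D\|h\|.
\]
\end{lemma}

\begin{proof}
The first integral equals $-\int h\dv(\theta\nabla v)dm$. The second equals $-\int h\dv(\theta X)dm$, where $X=\ip{\nabla u}{\nabla h'}\nabla v-\ip{\nabla v}{\nabla h'}\nabla u$. The second derivatives of $h'$ cancel in the divergence:
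\[
\dv X=\ip{\nabla u}{\nabla h'}\cL v-\ip{\nabla v}{\nabla h'}\cL u+\nabla^2u(\nabla v,\nabla h')-\nabla^2v(\nabla u,\nabla h').
\]
Since $|X|\le2L^3$, the Cauchy--Schwarz inequality concludes the proof.
\end{proof}

\section{The perturbation}\label{sec:construction}

In this section we construct $f$ and reduce Theorem \ref{thm:main} to Proposition \ref{prop:rigid}. It is convenient to rule out maps with Lipschitz constant $L/2$, for $L\ge2$; this only changes $C_\kappa$. Let $C_0$ be a large constant depending only on $\kappa$, and set
\begin{equation}\label{eq:param}
\Lambda=\frac{C_0L}{\eps},\quad \delta_1=\Lambda^{-3},\quad\delta_2=\Lambda^{-8},\quad\delta_3=\Lambda^{-15},\quad\tau=\Lambda^{-41},\quad K=\lceil\Lambda^{43}\rceil .
\end{equation}
We assume throughout that $\log n\ge\Lambda^{50}$.

\subsection{A tree of slabs}

Consider a rooted tree of depth $K$ in which every node other than a leaf has $8n$ children. Each node $\alpha$ carries unit vectors $\xi_\alpha,\eta_\alpha\in\R^n$, and the root carries $(e_1,e_2)$. The children of a node carrying $(\xi,\eta)$ come in four \emph{types}. There are $2n$ children of each type, indexed by $i\in\{1,\dots,n\}$ and a sign. They carry
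\[
\text{type }0:\ (\xi,\eta),\qquad
\text{type }r\in\{1,3\}:\ \Big(\frac{\xi\pm\delta_re_i}{|\xi\pm\delta_re_i|},\eta\Big),\qquad
\text{type }2:\ \Big(\xi,\frac{\eta\pm\delta_2e_i}{|\eta\pm\delta_2e_i|}\Big).
\]
Let $[\alpha]$ be the set of nodes on the path from the root to $\alpha$, with the root excluded and $\alpha$ included. Let $\partial\alpha$ be the set of nodes that are not on this path but whose parent is. Then $|\partial\alpha|\le8nK$.

Choose numbers $\omega_\alpha\in[1,2]$ such that each of the two families $(\omega_\alpha\xi_\alpha)_\alpha$ and $(\omega_\alpha\eta_\alpha)_\alpha$ is linearly independent over $\mathbb Q$. Almost every choice will do. For a large parameter $\lambda$ and a node $\alpha$ of depth $j$, define the \emph{phases}
\[
a_\alpha(x)=\lambda^{2j}\omega_\alpha\ip{\xi_\alpha}x\quad(j\ge1),\qquad b_\alpha(x)=\lambda^{2j+1}\omega_\alpha\ip{\eta_\alpha}x\quad(j\ge0).
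\]
Fix smooth $2\pi$-periodic functions $\chi$ and $w$ such that
\begin{itemize}
\item $0\le\chi\le1$, and the mean of $\chi$ is at most $1/(16nK)$;
\item $0\le w\le64nK$, the mean of $w$ is $1$, and $\chi=1$ on the support of $w$.
\end{itemize}
Define functions on $\R^n$ by
\[
W_\alpha=\prod_{\beta\in[\alpha]}w(a_\beta),\qquad
S_\alpha=\prod_{\beta\in[\alpha]}\chi(a_\beta)\prod_{\beta\in\partial\alpha}\big(1-\chi(a_\beta)\big),\qquad F=\sum_\alpha S_\alpha\sin b_\alpha,
\]
and finally
\[
f=1+\frac\eps2\Big(F-\int Fd\mu\Big).
\]
Given $x$, mark each non-root node $\beta$ independently with probability $\chi(a_\beta(x))$. Then $S_\alpha(x)$ is the probability that the set of nodes joined to the root through marked nodes is exactly $[\alpha]$. These events are disjoint, so $|F|\le1$ and $|f-1|\le\eps$.

\subsection{Proof of Theorem \ref{thm:main}}

We only need the following finitely many conditions on a probability measure $\nu$ on $\R^n$, imposed for all nodes $\alpha,\beta$:
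\begin{equation}\label{eq:H}
\Var(\nu)>\frac n3,\qquad\int W_\alpha W_\beta\,d\nu<2(64nK)^{|[\alpha]\cap[\beta]|},\qquad\int W_\alpha\sin b_\alpha\,d\nu>\frac\eps{10}.
\end{equation}
Taking $\beta$ to be the root gives in particular $\int W_\alpha d\nu<2$.

\begin{proposition}\label{prop:H}
For all sufficiently large $\lambda$, the measure $\nu=f\mu$ satisfies \eqref{eq:H}.
\end{proposition}

\begin{proof}
We have $\Var(\nu)=\inf_y\int|x-y|^2d\nu\ge(1-\eps)\Var(\mu)\ge n/2$.

A nontrivial integer combination of the phases is a linear form whose coefficient vector is a nonzero polynomial in $\lambda$ without constant term. Its norm therefore tends to infinity with $\lambda$. By the assumption on the Fourier transform of $\mu$, the phases modulo $2\pi$ converge in law under $\mu$ to independent uniform variables.

In this limit $\int W_\alpha W_\beta d\mu$ is the mean of $w^2$ raised to the power $|[\alpha]\cap[\beta]|$. The mean of $w^2$ is at most $64nK$ and $f\le3/2$, so the second condition follows. Also $\int Fd\mu\to0$ and $\int W_\alpha\sin b_\alpha\,d\mu\to0$. Finally, writing $\bar\chi$ for the mean of $\chi$ and using $w\chi=w$,
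\[
\int W_\alpha\sin b_\alpha\,F\,d\mu\longrightarrow\frac12(1-\bar\chi)^{|\partial\alpha|}\ge\frac14 .
\]
Hence the limit of $\int W_\alpha\sin b_\alpha\,d\nu$ is at least $\eps/8$.
\end{proof}

\begin{proposition}\label{prop:rigid}
If $C_0$ is large enough, then the following holds for all sufficiently large $\lambda$. For every $\kappa$-admissible manifold $(M,g,m)$ and every $(L/2)$-Lipschitz map $T:M\to\R^n$, the measure $T_\#m$ violates \eqref{eq:H}.
\end{proposition}

The threshold for $\lambda$ does not depend on $M$ or $T$. We prove Proposition \ref{prop:rigid} in the next two sections, and first deduce the theorem from it.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $\lambda$ large enough for both propositions. The integrands in \eqref{eq:H} are bounded and continuous, and $\Var$ is weakly lower semicontinuous. So \eqref{eq:H} defines a weakly open set of measures. This set contains $f\mu$ and contains no measure $T_\#m$ as in Proposition \ref{prop:rigid}. Hence $f\mu\notin\mathcal I_n(\kappa,L/2)$.
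\end{proof}

\section{Nondegeneracy of Lipschitz maps}

The Poincar\'e inequality shows that a map with variance of order $n$ has a large differential on average. We now show that, under a lower curvature bound, the differential is large outside a set of small measure. The estimate does not depend on any bound for the second derivatives of the map. Put $c_0=1/(8(2+\kappa))$.

\begin{proposition}\label{prop:rank}
Let $(M,g,m)$ be $\kappa$-admissible. Let $u=(u^1,\dots,u^n):M\to\R^n$ be smooth and $L$-Lipschitz, with $\|\nabla^2u\|<\infty$ and $\Var(u_\#m)\ge n/4$. Then
\[
m\Big(\frac1n\sum_{i=1}^n|\nabla u^i|<\frac{c_0}L\Big)\le\frac{CL^4}{\sqrt n}.
\]
\end{proposition}

\begin{proof}
We may assume that $\int u\,dm=0$, so that $\|u\|\le L\sqrt n$. Put
\[
U=(1+\kappa-\cL)^{-1}u=\int_0^\infty e^{-(1+\kappa)t}P_tu\,dt,\qquad Q=\sum_i\ip{\nabla u^i}{\nabla U^i}.
\]
(The function $Q$ is a resolvent version of the trace of the Stein kernel used in \cite{NP}.) By \eqref{eq:grad}, $U$ is $L$-Lipschitz. Moreover $\|\cL U\|\le\|u\|\le L\sqrt n$, so $\|\nabla^2U\|\le CL\sqrt n$ by \eqref{eq:boch}. The spectral gap gives
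\[
\int Q\,dm=\int\ip u{-\cL U}dm\ge\frac{\|u\|^2}{2+\kappa}\ge2c_0n.
\]
Since $Q\le L\sum_i|\nabla u^i|$, by Chebyshev's inequality it suffices to prove that $\Var_m(Q)\le CL^4n^{3/2}$.

Let $\varphi$ be a smooth function, constant outside a compact set, with $\int\varphi\,dm=0$ and $\|\varphi\|=1$. Set $\sigma=n^{-1/2}$ and $\psi=\int_0^\sigma P_t\varphi\,dt$, so that $\varphi=P_\sigma\varphi-\cL\psi$. The spectral theorem and \eqref{eq:boch} give
\[
\|\nabla P_\sigma\varphi\|\le\sigma^{-1/2},\qquad\|\nabla\psi\|\le\sigma^{1/2},\qquad\|\nabla^2\psi\|\le C.
\]

\emph{Low frequencies.} Let $X=\sum_iu^i\nabla U^i$ and $G=\ip u{-\cL U}$. Then $Q=\dv X+G$ and $|X|\le L|u|$. The map $-\cL U=u-(1+\kappa)U$ is $CL$-Lipschitz, so $\|\nabla G\|\le CL^2\sqrt n$, and hence $\Var_m(G)\le CL^4n$. As $P_\sigma\varphi$ has mean zero,
\[
\Big|\int QP_\sigma\varphi\,dm\Big|\le\|X\|\,\|\nabla P_\sigma\varphi\|+\Var_m(G)^{1/2}\le CL^2\sqrt{n/\sigma}.
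\]

\emph{High frequencies.} We have
\[
-\int Q\,\cL\psi\,dm=\sum_i\int\Big(\nabla^2U^i(\nabla u^i,\nabla\psi)+\nabla^2u^i(\nabla U^i,\nabla\psi)\Big)dm.
\]
To remove the Hessian of $u$, write
\[
\nabla^2u^i(\nabla U^i,\nabla\psi)=\big\langle\nabla U^i,\nabla\ip{\nabla u^i}{\nabla\psi}\big\rangle-\nabla^2\psi(\nabla U^i,\nabla u^i)
\]
and integrate the first term by parts. This yields
\[
-\int Q\,\cL\psi\,dm=\sum_i\int\Big(\nabla^2U^i(\nabla u^i,\nabla\psi)-\cL U^i\ip{\nabla u^i}{\nabla\psi}-\nabla^2\psi(\nabla U^i,\nabla u^i)\Big)dm.
\]
The first sum is at most $\|\nabla^2U\|\cdot L\sqrt n\cdot\|\nabla\psi\|\le CL^2n\sqrt\sigma$ in absolute value. The second is at most $\|\cL U\|\cdot L\|\nabla\psi\|\le L^2\sqrt{n\sigma}$. The tensor $\sum_i\nabla U^i\otimes\nabla u^i$ has rank at most $n$ and operator norm at most $L^2$, so the third is at most $L^2\sqrt n\,\|\nabla^2\psi\|\le CL^2\sqrt n$.

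Altogether $|\int Q\varphi\,dm|\le CL^2n^{3/4}$. Taking the supremum over $\varphi$ proves the variance bound.
\end{proof}

\section{Rigidity of Lipschitz maps}

We now prove Proposition \ref{prop:rigid}. Suppose that $(M,g,m)$ is $\kappa$-admissible, that $T:M\to\R^n$ is $(L/2)$-Lipschitz, and that $T_\#m$ satisfies \eqref{eq:H}. We will reach a contradiction for large $\lambda$. The symbols $O(\cdot)$ and $o(\cdot)$ refer to the limit $\lambda\to\infty$. They may depend on $n,L,\eps,\kappa$ and on the fixed choices of Section \ref{sec:construction}, but they are \emph{uniform in $M$ and $T$}. The constants $C$ still depend only on $\kappa$, and not on $C_0$.

By Lemma \ref{lem:good}, for each $k=0,\dots,2K$ we can choose $s_k$ with $\lambda^{-k-2/3}\le\sqrt{s_k}\le\lambda^{-k-1/3}$ such that the smooth map $T_k:=P_{s_k}T$ satisfies
\begin{equation}\label{eq:Tk}
\|T-T_k\|=o(\sqrt{s_k}),\qquad\|\cL T_k\|+\|\nabla^2T_k\|=O(1/\sqrt{s_k}).
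\end{equation}
For large $\lambda$ each $T_k$ is $L$-Lipschitz, by \eqref{eq:grad}, and its law has variance at least $n/4$.

Call a locally Lipschitz function $\theta$ on $M$ \emph{$k$-regular} if $\sup|\theta|=O(1)$ and $\|\nabla\theta\|=O(1/\sqrt{s_k})$. Products of $k$-regular functions are $k$-regular. So is any fixed smooth function of the inner products $\ip{\nabla T_k^i}{\nabla T_k^{i'}}$, by \eqref{eq:Tk}. If $\alpha$ has depth $j$, then $W_\alpha(T)$ is $k$-regular for $k\ge2j$, because its gradient is $O(\lambda^{2j})$.

\subsection{Semicontinuity}

Given unit vectors $\xi,\eta\in\R^n$, put
\[
v_k=\ip\xi{T_k},\quad u_k=\ip\eta{T_k},\quad p_k=\nabla v_k,\quad q_k=\nabla u_k,\quad Z_k=(p_k,\,p_k\wedge q_k).
\]
By Lemma \ref{lem:ibp} and \eqref{eq:Tk}, if $\theta$ is $k$-regular, $h'$ is smooth and $L$-Lipschitz, and $h$ is Lipschitz with $\|h\|=o(\sqrt{s_k})$, then
\begin{equation}\label{eq:null}
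\int\theta\ip{\nabla h}{p_k}dm=o(1),\qquad\int\theta\ip{\nabla h\wedge\nabla h'}{p_k\wedge q_k}dm=o(1).
\end{equation}

\begin{lemma}\label{lem:lsc}
Let $k<2K$. Let $\varrho$ be either the constant $1$ or the function $w(\lambda^{k+1}\omega\ip\xi T)$, where $\omega\in[1,2]$. For all $k$-regular $\theta_1,\theta_2$,
\begin{equation}\label{eq:weak}
\int\big\langle\varrho Z_{k+1}-Z_k,\ (\theta_1p_k,\theta_2\,p_k\wedge q_k)\big\rangle dm=o(1).
\end{equation}
Consequently, for every $k$-regular $\theta\ge0$,
\begin{equation}\label{eq:lsc}
\int\theta\varrho|Z_{k+1}|dm\ge\int\theta|Z_k|dm-o(1),\qquad\int\theta\varrho|p_{k+1}\wedge q_{k+1}|dm\ge\int\theta|p_k\wedge q_k|dm-o(1).
\end{equation}
\end{lemma}

\begin{proof}
Both $h_1=v_{k+1}-v_k$ and $h_2=u_{k+1}-u_k$ have norm $o(\sqrt{s_k})$, and
\[
Z_{k+1}-Z_k=(\nabla h_1,\ \nabla h_1\wedge\nabla u_{k+1}-\nabla h_2\wedge\nabla v_k).
\]
So \eqref{eq:null} gives \eqref{eq:weak} for $\varrho=1$.

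In the other case we may replace $\varrho$ by $\tilde\varrho=w(\lambda^{k+1}\omega v_{k+1})$, since $\|\varrho-\tilde\varrho\|=O(\lambda^{k+1}\|T-T_{k+1}\|)=o(1)$. Let $H$ be a periodic primitive of $w-1$, and let $h=H(\lambda^{k+1}\omega v_{k+1})/(\lambda^{k+1}\omega)$. Then $|h|=O(\lambda^{-k-1})=o(\sqrt{s_k})$ and
\[
(\tilde\varrho-1)Z_{k+1}=(\nabla h,\ \nabla h\wedge\nabla u_{k+1}).
\]
Another application of \eqref{eq:null} proves \eqref{eq:weak}.

For the first inequality in \eqref{eq:lsc}, fix $t>0$ and take $\theta_1=\theta_2=\theta(|Z_k|^2+t^2)^{-1/2}$ in \eqref{eq:weak}. Since $x^2/\sqrt{x^2+t^2}\ge x-t$, we obtain the inequality with an additional error $t\sup\theta$, and $t$ is arbitrary. For the second, take $\theta_1=0$ and $\theta_2=\theta(|p_k\wedge q_k|^2+t^2)^{-1/2}$.
\end{proof}

\subsection{Growth of the area}

For tangent vectors $p,q$ at the same point, let
\[
\Psi(p,q)=|p\wedge q|+\big(|p|^2+|p\wedge q|^2\big)^{1/2}.
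\]
This is a norm in $p$ and a convex function of $q$, and $|p|\le\Psi(p,q)\le3L|p|$ when $|q|\le L$. For a node $\alpha$ of depth $j$, define
\[
m_\alpha=W_\alpha(T)\,m,\qquad\Psi_\alpha^k=\Psi\big(\nabla\ip{\xi_\alpha}{T_k},\nabla\ip{\eta_\alpha}{T_k}\big),\qquad\Phi(\alpha)=\int\Psi_\alpha^{2j}\,dm_\alpha .
\]
By \eqref{eq:H} the total mass of $m_\alpha$ is less than $2$, so
\begin{equation}\label{eq:bounded}
0\le\Phi(\alpha)\le6L^2 .
\end{equation}
If $j<K$ and $\beta$ is a child of $\alpha$, then Lemma \ref{lem:lsc}, applied with $k=2j$ and with $k=2j+1$, gives
\begin{equation}\label{eq:mono}
\int\Psi_\alpha^{2j+1}dm_\alpha\ge\Phi(\alpha)-o(1),\qquad\Phi(\beta)\ge\int\Psi_\beta^{2j+1}dm_\alpha-o(1).
\end{equation}
For $j<K$, let $B_j$ be the set on which $\frac1n\sum_i|\nabla T^i_{2j+1}|<c_0/L$. By Proposition \ref{prop:rank},
\begin{equation}\label{eq:Bj}
m(B_j)\le CL^4/\sqrt n.
\end{equation}

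\begin{lemma}\label{lem:step}
Let $C_0$ and then $\lambda$ be large enough. For every node $\alpha$ of depth $j<K$ there is a type such that the average of $\Phi$ over the $2n$ children of that type is at least
\[
\Phi(\alpha)+\tau-2m_\alpha(B_j).
\]
\end{lemma}

\begin{proof}
If $m_\alpha(B_j)>\tau$, then type $0$ works by \eqref{eq:mono}. Assume that $m_\alpha(B_j)\le\tau$, and suppose, for a contradiction, that the average of $\Phi$ over the children of each type is at most $\Phi(\alpha)+\tau$. By \eqref{eq:mono}, for each type,
\begin{equation}\label{eq:stable}
\avg_\beta\int\big(\Psi_\beta^{2j+1}-\Psi_\alpha^{2j+1}\big)dm_\alpha\le2\tau,
\end{equation}
and type $0$ also gives
\begin{equation}\label{eq:stable0}
\int\big(\Psi_\alpha^{2j+1}-\Psi_\alpha^{2j}\big)dm_\alpha\le\tau+o(1).
\end{equation}
Take $(\xi,\eta)=(\xi_\alpha,\eta_\alpha)$. Write $p,q,Z$ for $p_{2j},q_{2j},Z_{2j}$, and $p',q',Z'$ for $p_{2j+1},q_{2j+1},Z_{2j+1}$. Put $J_i=\nabla T_{2j+1}^i$.

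\medskip\noindent\emph{Step 1: $p'$ and $p'\wedge q'$ are rarely small.}
We first dispose of the normalization of the rotated vectors. For a unit vector $\zeta$ and $\delta\in\{\delta_1,\delta_2,\delta_3\}$,
\[
\avg_{i,\pm}\big(|\zeta\pm\delta e_i|-1\big)_+\le\delta/\sqrt n+\delta^2/2\le\delta^2 .
\]
Dividing either argument of $\Psi$ by $t>0$ decreases $\Psi$ by at most $(t-1)_+\Psi$, and all the values of $\Psi$ below are at most $6L^2$. Define
\[
G_r=\avg_{i,\pm}\Psi(p'\pm\delta_rJ_i,q')-\Psi(p',q')\quad(r=1,3),\qquad G_2=\avg_{i,\pm}\Psi(p',q'\pm\delta_2J_i)-\Psi(p',q').
\]
These functions are nonnegative by convexity. Since $\tau\le\delta_r^2$, \eqref{eq:stable} implies
\begin{equation}\label{eq:G}
\int G_r\,dm_\alpha\le2\tau+12L^2\delta_r^2\le14L^2\delta_r^2\qquad(r=1,2,3).
\end{equation}

For any norm, the average of the norms of $x+y$ and $x-y$ is at least the norm of $y$. Hence, for $r=1,3$ and outside $B_j$, we have $G_r\ge c_0\delta_r/L-3L|p'|$. This is at least $c_0\delta_r/(2L)$ where $|p'|\le\delta_r\Lambda^{-2}$. By \eqref{eq:G} and $m_\alpha(B_j)\le\tau$, we get $m_\alpha(|p'|\le\delta_r\Lambda^{-2})\le CL^3\delta_r$. In particular,
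\begin{equation}\label{eq:small1}
m_\alpha\big(|p'|\le\Lambda^{-5}\big)\le CL/\Lambda,\qquad m_\alpha\big(|p'|\le\Lambda^{-17}\big)\le C\Lambda^{-12}.
\end{equation}

For a unit tangent vector $e$ we have $|e\wedge J_i|\ge|J_i|-|\ip e{J_i}|$ and $\sum_i\ip e{J_i}^2\le L^2$. So, outside $B_j$,
\[
\avg_i|p'\wedge J_i|\ge|p'|\Big(\frac{c_0}L-\frac L{\sqrt n}\Big)\ge\frac{c_0|p'|}{2L}.
\]
Use this for the first summand of $\Psi$, and convexity for the second. We find that $G_2\ge c_0\delta_2|p'|/(2L)-|p'\wedge q'|$ outside $B_j$. Therefore $G_2\ge c_0\delta_2\Lambda^{-5}/(4L)$ at the points outside $B_j$ where $|p'|>\Lambda^{-5}$ and $|p'\wedge q'|\le\Lambda^{-9}|p'|$. By \eqref{eq:G} these points have $m_\alpha$-measure at most $CL^3\delta_2\Lambda^5\le CL/\Lambda$. Together with \eqref{eq:small1} and $m_\alpha(B_j)\le\tau$, this gives
\begin{equation}\label{eq:small2}
m_\alpha\big(|p'\wedge q'|\le\Lambda^{-9}|p'|\big)\le CL/\Lambda .
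\end{equation}

\medskip\noindent\emph{Step 2: $Z$ and $Z'$ are almost parallel.}
Put
\[
Y=(y,z)=\frac Z{\sqrt{|Z|^2+\tau^2}},\qquad Y'=(y',z')=\frac{Z'}{|Z'|},
\]
with $Y'=0$ where $Z'=0$. Note that $z=y\wedge q$ and $z'=y'\wedge q'$. By \eqref{eq:stable0} and the second inequality in \eqref{eq:lsc}, we have $\int(|Z'|-|Z|)dm_\alpha\le\tau+o(1)$. By \eqref{eq:weak},
\[
\int\ip{Z'}Ydm_\alpha=\int\ip ZYdm_\alpha+o(1)\ge\int|Z|dm_\alpha-2\tau-o(1).
\]
Since $|Y|\le1$, it follows that
\[
\int|Z'|\,|Y'-Y|^2dm_\alpha\le2\int\big(|Z'|-\ip{Z'}Y\big)dm_\alpha\le8\tau .
\]
Now split according to whether $|p'|\le\Lambda^{-17}$. Using $|Z'|\ge|p'|$, \eqref{eq:small1} and the Cauchy--Schwarz inequality, we obtain
\begin{equation}\label{eq:parallel}
\int|Y'-Y|\,dm_\alpha\le C\Lambda^{-12}+(16\tau\Lambda^{17})^{1/2}\le C\Lambda^{-12}.
\end{equation}
Since $|Z'|\le2L|p'|$, the inequality $|z'|<2\Lambda^{-10}$ implies $|p'\wedge q'|\le\Lambda^{-9}|p'|$. Hence \eqref{eq:small2}, \eqref{eq:parallel} and Markov's inequality give
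\begin{equation}\label{eq:small3}
m_\alpha\big(|z|<\Lambda^{-10}\big)\le CL/\Lambda .
\end{equation}

\medskip\noindent\emph{Step 3: the density cannot oscillate in the direction $\eta$.}
Define a $1$-form on $M$ by
\[
\ell(e)=\frac{\ip{y\wedge e}z}{|z|^2+\Lambda^{-22}} .
\]
We have $|z-y\wedge q'|\le|z-z'|+L|y'-y|\le2L|Y'-Y|$. Therefore
\[
|1-\ell(q')|=\frac{|\Lambda^{-22}+\ip{z-y\wedge q'}z|}{|z|^2+\Lambda^{-22}}\le\Lambda^{-2}+\mathbf 1_{\{|z|<\Lambda^{-10}\}}+2L\Lambda^{11}|Y'-Y| .
\]
By \eqref{eq:parallel} and \eqref{eq:small3},
\begin{equation}\label{eq:ell}
\int|1-\ell(q')|\,dm_\alpha\le CL/\Lambda=C\eps/C_0 .
\end{equation}

On the other hand, $W_\alpha(T)\ell(e)=\theta\ip{p\wedge e}{p\wedge q}$ for a $2j$-regular function $\theta$. Moreover $\sin b_\alpha(T_{2j+1})\,q'=\nabla h$, where
\[
h=-\frac{\cos b_\alpha(T_{2j+1})}{\lambda^{2j+1}\omega_\alpha},\qquad|h|=o(\sqrt{s_{2j}}).
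\]
Also $\|b_\alpha(T)-b_\alpha(T_{2j+1})\|=o(1)$ by \eqref{eq:Tk}. So \eqref{eq:null}, with $h'=v_{2j}$, gives
\[
\int\sin b_\alpha(T)\,\ell(q')\,dm_\alpha=\int\theta\ip{p\wedge\nabla h}{p\wedge q}dm+o(1)=o(1).
\]
Combining this with \eqref{eq:ell},
\[
\int W_\alpha\sin b_\alpha\,d(T_\#m)=\int\sin b_\alpha(T)\,dm_\alpha\le\frac{C\eps}{C_0}+o(1).
\]
For large $C_0$ and $\lambda$ this contradicts the third condition in \eqref{eq:H}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:rigid}}

Fix, for each node other than a leaf, a type as in Lemma \ref{lem:step}. Let $\alpha_0,\dots,\alpha_K$ be the random path that starts at the root and moves at each step to a uniformly chosen child of the selected type. Put $\overline W_j=\mathbb E\,W_{\alpha_j}$. By Lemma \ref{lem:step} and $\Phi(\alpha_0)\ge0$,
\[
\mathbb E\,\Phi(\alpha_K)\ge K\tau-2\sum_{j<K}\int_{B_j}\overline W_j(T)\,dm .
\]
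Two independent copies of the path agree during their first $l$ steps with probability $(2n)^{-l}$. The second condition in \eqref{eq:H} therefore gives a bound that does not involve $n$:
\[
\|\overline W_j(T)\|^2\le2\sum_{l=0}^j(2n)^{-l}(64nK)^l\le4(32K)^K .
\]
By \eqref{eq:Bj} and the Cauchy--Schwarz inequality,
\[
\mathbb E\,\Phi(\alpha_K)\ge\Lambda^2-CK(32K)^{K/2}L^2n^{-1/4}.
\]
Since $K\le2\Lambda^{43}$ and $\log n\ge\Lambda^{50}$, the last term is at most $1$ when $C_0$ is large. Thus $\mathbb E\,\Phi(\alpha_K)\ge\Lambda^2-1>6L^2$, which contradicts \eqref{eq:bounded}. This completes the proof of Proposition \ref{prop:rigid}, and hence of Theorem \ref{thm:main}. \qed

\section{Applications}\label{sec:app}

\subsection{Changes of metric and log-concave sources}

Let $I$ be the Gaussian isoperimetric profile and let $\nu^+$ denote Minkowski content. The Gaussian isoperimetric inequality with constant $c$ states that $\nu^+(A)\ge cI(\nu(A))$ for all Borel sets $A$.

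\begin{proof}[Proof of Corollary \ref{cor:euc}]
We have $\nu^+(A)\ge(1-\eps)\gamma_n^+(A)\ge(1-\eps)I(\gamma_n(A))$. The function $I$ is concave, symmetric about $1/2$ and vanishes at $0$. As $\nu\le(1+\eps)\gamma_n$, it follows that $I(\nu(A))\le(1+\eps)I(\gamma_n(A))$. This gives the isoperimetric inequality. The eigenvalue bounds follow from the min-max principle.

A metric as in the second item is complete. It would make $(\R^n,g,\nu)$ a $0$-admissible manifold, and the identity map to Euclidean space would be $L$-Lipschitz. This contradicts Theorem \ref{thm:main}.

For the third item, let $X$ be a log-concave random vector in $\R^d$ with Poincar\'e constant at most $1$, and suppose that $T(X)\sim\nu$ with $T$ $L$-Lipschitz. By Kirszbraun's theorem we may assume that $T$ is defined on $\R^d$. Let $G$ be an independent standard Gaussian vector. For $0<t<1$, the vector $X_t=\sqrt{1-t}\,X+\sqrt t\,G$ has a smooth positive log-concave density, and its Poincar\'e constant is at most $1$. Its law thus makes $\R^d$ a $0$-admissible manifold. Since $T(X_t)\to T(X)$ as $t\to0$, we would get $\nu\in\mathcal I_n(\kappa,L)$.
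\end{proof}

\subsection{An example in infinite dimension}

Let $\gamma_\infty$ be the standard Gaussian measure on $\R^{\mathbb N}$, equipped with the (possibly infinite) $\ell^2$ distance. This is Wiener space with its Cameron--Martin distance, the source of the Brownian transport map \cite{MS}.

\begin{corollary}
For every $0<\eps\le\frac12$ there is a probability measure $\nu=f\gamma_\infty$ with $|f-1|\le\eps$ that is not a Lipschitz image of any weighted manifold with $\Ric_V$ bounded below and a positive spectral gap. It is not a Lipschitz image of $\gamma_\infty$ either.
\end{corollary}

\begin{proof}
Let $\nu_k=f_k\gamma_{n_k}$ be given by Theorem \ref{thm:main} with $\kappa=L=k$ and with $2^{-k-1}\eps$ in place of $\eps$. Put $\nu=\bigotimes_{k\ge1}\nu_k$. Its density $\prod_kf_k$ lies in $[1-\eps,1+\eps]$.

After rescaling the metric, a manifold as in the statement is $\kappa$-admissible for some $\kappa$. Composing a Lipschitz transport map onto $\nu$ with the projection onto the $k$-th factor gives a contradiction for large $k$.

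If the source is $\gamma_\infty$, we obtain in the same way an $L$-Lipschitz map $T$ onto $\nu_k$, for some $k\ge L$. The conditional expectations of $T$ given the first $d$ coordinates are $L$-Lipschitz maps on $(\R^d,\gamma_d)$, and they converge to $T$ in $L^2$ as $d\to\infty$. Hence $\nu_k\in\mathcal I_{n_k}(k,k)$, again a contradiction.
\end{proof}

\subsection{The log-concave case}

Our examples oscillate at very small scales, and the proof says nothing about log-concave targets. For these, the Hessian metrics of \cite{Kol} provide positively curved models, but they need not dominate a fixed multiple of the Euclidean metric. This leaves the following form of the converse.

\begin{question}
Is there a universal constant $L$ such that every log-concave measure on $\R^n$ with logarithmic Sobolev constant at most $1$ belongs to the weak closure of the $L$-Lipschitz images of $\mathrm{CD}(1,\infty)$ manifolds?
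\end{question}

\end{document}
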